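# The second-order term in the Erdős–Simonovits problem for triangle-free graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $k\ge5$, we prove that the largest minimum degree of an $n$-vertex triangle-free graph with chromatic number at least $k$ is $n/3-\Theta(n^{1-1/(k-2)})$. In particular, the four-colour theorem of Brandt and Thomassé holds at minimum degree $n/3$, and even down to $n/3-cn^{2/3}$. This is best possible apart from the constant $c$.

## 1. Introduction

Let $\psi_k(n)$ be the largest minimum degree of an $n$-vertex triangle-free graph with chromatic number at least $k$. The problem of determining this function goes back to Erdős and Simonovits [4].

### Previous results

It is known that $\psi_3(n)=2n/5+O(1)$ (Andrásfai, Erdős and Sós [1]) and $\psi_4(n)=10n/29+O(1)$ (Häggkvist [5], Jin [7]). For $k\ge5$, the best previous results that I know of are the following.

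- Hajnal (see [4]) showed that $\psi_k(n)\ge n/3-o(n)$.
- Brandt and Thomassé [3] proved that $\delta(G)>n/3$ implies $\chi(G)\le4$, so $\psi_k(n)\le n/3$. This left open the case $\delta(G)=n/3$, where the VC-dimension method of Łuczak and Thomassé [12] gives the bound $1665$.
- Bourneuf, Charbit and Thomassé [2] proved that $\delta(G)\ge n/3-n^{1-\varepsilon}$ bounds $\chi(G)$ in terms of $\varepsilon$. They also showed that $\delta(G)\ge n/3-n^{1-o(1)}$ gives no bound.
- Kim, Liu, Shangguan, Wang, Wu and Xue [9] proved that graphs with $\delta(G)\ge n/3-o(n)$ and $\chi(G)\to\infty$ resemble Hajnal's construction.

These results do not determine the order of $n/3-\psi_k(n)$ for any $k\ge5$. For $k=5$, they do not show that it is positive.

### New results

**Theorem 1.** For every fixed $k\ge5$,
$$\psi_k(n)=\frac n3-\Theta_k\!\left(n^{1-\frac1{k-2}}\right).$$
In particular, there is an absolute constant $c>0$ such that every $n$-vertex triangle-free graph with $\delta(G)\ge n/3-cn^{2/3}$ is $4$-colourable.

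Together with Häggkvist's example, this gives the exact bound in the theorem of [2] for all but countably many $\varepsilon$.

**Corollary 2.** Let $0<\varepsilon<1$ with $1/\varepsilon\notin\mathbb Z$. For large $n$, the maximum chromatic number of an $n$-vertex triangle-free graph with $\delta(G)\ge n/3-n^{1-\varepsilon}$ is exactly $\max\{4,\lfloor1/\varepsilon\rfloor+2\}$.

Theorem 1 follows from a structure theorem that holds a linear distance below the threshold.

**Theorem 3.** There is $\eta_0>0$ with the following property. Let $G$ be an $n$-vertex triangle-free graph with $\chi(G)\ge5$ and $\delta(G)=n/3-t$, where $t\le\eta_0n$. Then $t>0$, and $G$ has an independent set $P$ such that

1. $G-P$ has at most $7t$ non-isolated vertices;
2. every odd cycle of $G-P$ has length at least $2n/(9t)$.

The constant $\eta_0$ comes from a compactness argument and is not made explicit.

### Method

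The key idea is due to Łuczak, Polcyn and Reiher [11]: the Brandt–Thomassé structure already follows from a common-neighbour condition on at most twelve vertices. At minimum degree exactly $n/3$ this condition can fail. A failure, however, forces equality in a double count and produces a regular graph on six or twelve vertices.

Section 4 analyses these graphs. It allows vertices of weight zero, which lets us pass below the threshold by taking limits. Section 3 treats the degenerate case in which there are three disjoint independent sets of size about $n/3$.

The use of odd girth and of Schrijver graphs in this problem comes from [2].

## 2. Tools

A graph has property $\mathcal D_k$ if, for every $1\le m\le k$ and every sequence of $3m$ vertices, some vertex is adjacent to at least $m+1$ terms of the sequence. Repetitions are allowed and counted.

The *Andrásfai graph* $\Gamma_j$ has vertex set $\mathbb Z/(3j-1)$. Two vertices are adjacent if their difference lies in $\{j,\dots,2j-1\}$.

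The *Vega graphs* are built from $\Gamma_j$, $j\ge2$, as follows. Call $0,\dots,j-1$ red, $j,\dots,2j-1$ green, and the other vertices blue. Add a hexagon $avcubw$. Join $a,u$ to the red vertices, $b,v$ to the green ones, and $c,w$ to the blue ones. Add an edge $xy$, and join $x$ to $a,b,c$ and $y$ to $u,v,w$. Finally, one may delete $y$, the vertex $2j-1$, or both.

**Theorem A** ([11, Theorems 1.2 and 1.3(a)]). A maximal triangle-free graph satisfies $\mathcal D_4$ if and only if it is a blow-up of an Andrásfai or Vega graph. If it satisfies $\mathcal D_3$ and does not contain the Grötzsch graph, it is a blow-up of an Andrásfai graph.

About the Grötzsch graph we need only that it has a vertex of degree five.

**Theorem B** (Kierstead, Szemerédi and Trotter [8]). For each $d\ge2$ there is $c_d$ such that every $N$-vertex graph with no odd cycle shorter than $c_dN^{1/d}$ is $(d+1)$-colourable.

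**Lemma 4.** A blow-up of an Andrásfai or Vega graph has a set of at most four vertices that intersects every maximal independent set.

*Proof.* It suffices to treat the base graphs.

Consider an independent set of $\Gamma_j$ containing $0$, and represent its elements in $(-j,j)$. The difference between its extreme elements is at most $2j-2$ and is not in $[j,2j-1]$. So every independent set lies within $j$ consecutive vertices. Hence $\{0,j,2j\}$ intersects all maximal independent sets, and no independent set contains all three colours.

Suppose that a maximal independent set of a Vega graph misses $x,a,b,c$. It contains a neighbour of $x$, which must be $y$. It therefore misses $u,v,w$. As it contains a neighbour of each of $a,b,c$, it contains a red, a green and a blue vertex. This is impossible. ∎

The next lemma is due to Liu, Shangguan, Skokan and Xu [10]. We include a short proof.

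**Lemma 5.** Let $G$ be an $n$-vertex triangle-free graph in which any two non-adjacent vertices, distinct or not, have at least $\varepsilon n$ common neighbours. Then $G$ is a blow-up of a graph whose order is bounded in terms of $\varepsilon$.

*Proof.* Suppose that the neighbourhoods shatter $\{v_1,\dots,v_d\}$. Choose $u_j$ adjacent to $v_l$ exactly when $l>j$. The sets $N(u_j)\cap N(v_j)$ are pairwise disjoint, so $d\le1/\varepsilon$.

Thus the pairwise intersections of neighbourhoods also have bounded VC-dimension. By the $\varepsilon$-net theorem [6], some set $Y$ of bounded size contains a common neighbour of every non-adjacent pair. Two vertices are then adjacent exactly when their neighbourhoods in $Y$ are disjoint. ∎

## 3. Three independent thirds

**Proposition 6.** Let $G_i$ be finite triangle-free graphs with $\chi(G_i)\ge5$. Let $\omega_i$ be nonnegative vertex weights of total $3$ with $\min_v\omega_i(N(v))\ge1-o(1)$. Suppose that $G_i$ has disjoint independent sets $A_i,B_i,C_i$, each of weight $1+o(1)$. Then
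$$\limsup_{i\to\infty}\ \max\{\omega_i(I): I\text{ independent in }G_i\}\ge2.$$

Throughout this section we assume that the conclusion fails, and we derive a contradiction.

### The limit graph

We use an ultraproduct to remove the error terms. Fix a non-principal ultrafilter, and take all limits along it. Let $G$ be the ultraproduct of the $G_i$, with vertex set $V$. It is triangle-free.

A set $E\subseteq V$ is *internal* if it is the ultraproduct of sets $E_i\subseteq V(G_i)$. Put $\mu(E)=\lim\omega_i(E_i)$. This is a finitely additive measure with $\mu(V)=3$. Every neighbourhood is internal and independent, and has measure at least $1$. The sets $A,B,C$ are disjoint, independent and of measure $1$.

Write $\lesssim$ and $\approx$ for inclusion and equality up to null sets. In this section, a set *meets* another if their intersection has positive measure, and *avoids* it otherwise.

Call a set *closed* if it has the form $\{v:\lim g_i(v_i)=0\}$ for uniformly bounded functions $g_i\ge0$ on $V(G_i)$. Internal sets are closed, as are finite unions and intersections of closed sets. So is any set defined by a non-strict linear inequality in finitely many numbers $\mu(N(v)\cap E)$, with each $E$ internal.

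Our assumptions imply:

**(a)** No independent internal set has measure $2$.

**(b)** $V$ is not covered by four independent closed sets.

For (b), suppose there were such a cover. Colour each vertex of $G_i$ by an index at which the four defining functions take their minimum. The limiting colour classes lie in the four closed sets. The colouring of $G_i$ is therefore proper for ultrafilter-almost all $i$, a contradiction.

We use two kinds of independent closed sets.

- $\operatorname{In}(U)=\{v:N(v)\lesssim U\}$ is closed. It is independent if $\mu(U)<2$.
- $\operatorname{Maj}(Z)$ is the internal set defined by $\omega_i(N(v_i)\cap Z_i)>\omega_i(Z_i)/2$. It is independent. If $\mu(Z)>0$, it contains every $v$ with $Z\lesssim N(v)$.

We also use the following form of double counting.

**(c)** Let $E,F$ be internal with $\mu(F)>0$. If the neighbourhood of every vertex of $E$ avoids $F$, then the neighbourhood of some vertex of $F$ avoids $E$.

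To see this, take a vertex of $E_i$ with the heaviest neighbourhood in $F_i$ and a vertex of $F_i$ with the lightest neighbourhood in $E_i$. Then count the weighted edges between the two sets.

Below, $M$ always denotes the neighbourhood of an arbitrary vertex.

### Step 1: two splittings

**Claim 1.** There are no independent internal sets $R,P,P',Q,Q'$ of measure $1$ such that $(R,P,P')$ and $(R,Q,Q')$ both partition $V$ up to null sets and $\mu(P\cap Q)=1/2$.

*Proof.* Suppose there are. Put
$$Q_1=P\cap Q,\quad Q_2=P\cap Q',\quad Q_3=P'\cap Q',\quad Q_4=P'\cap Q,$$
with indices modulo $4$. Each has measure $1/2$, and each $Q_j\cup Q_{j+1}$ is independent. By (a), we may assume there is an edge $pq$ with $p\in Q_1$ and $q\in Q_3$.

We have $N(p)\lesssim Q_3\cup R$ and $N(q)\lesssim Q_1\cup R$. These neighbourhoods are disjoint. Hence $R$ splits into halves $R_1,R_3$ with
$$N(q)\approx Q_1\cup R_1,\qquad N(p)\approx Q_3\cup R_3.$$
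Every vertex of $Q_1\cap N(q)$ has the same neighbourhood as $p$ up to a null set, and similarly for $Q_3\cap N(p)$ and $q$. Thus, for $j=1,3$,
$$M\text{ meets }Q_j\quad\Longrightarrow\quad M\text{ avoids }Q_{j+2}\cup R_{j+2}.\tag{1}$$

Suppose first that there is no edge between $Q_2$ and $Q_4$. Then every vertex of $Q_2\cup Q_4$ has neighbourhood $\approx R$. So if $M$ meets $Q_2\cup Q_4$, it avoids $R$ and one of $Q_1,Q_3$. Otherwise (1) shows that $M$ is $Q_1\cup R_1$, $Q_3\cup R_3$ or $R$, up to a null set. The four sets
$$\operatorname{In}(Q_j\cup Q_2\cup Q_4),\quad\operatorname{Maj}(R_j)\qquad(j=1,3)$$
now contradict (b).

Hence there is such an edge. We obtain halves $R_2,R_4$ of $R$, and (1) holds for all $j$. Exchanging the indices $2$ and $4$ if necessary, we may assume
$$\mu(R_1\cap R_2)=\mu(R_3\cap R_4)>0.$$
Let $K_1=\operatorname{Maj}(R_1\cap R_2)$ and $K_3=\operatorname{Maj}(R_3\cap R_4)$.

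If $N(v)$ meets at most one $Q_j$, then $N(v)\approx R$ or $N(v)\approx Q_j\cup R_j$. In either case $v\in K_1\cup K_3$. By (1), all remaining vertices lie in one of
$$K_j=\operatorname{In}(Q_1\cup Q_3\cup Q_j\cup R_j)\setminus(K_1\cup K_3),\qquad j=2,4.$$

Suppose two vertices of $K_2$ are adjacent. Their neighbourhoods partition $Q_1\cup Q_3\cup Q_2\cup R_2$, which has measure $2$. One of them meets $Q_3$ and so avoids $R_1$. The other then contains almost all of $R_1\cap R_2$, which puts its vertex in $K_1$. So $K_2$ is independent, and likewise $K_4$. This contradicts (b). ∎

### Step 2: linked triples

Call two vertices from different parts among $A,B,C$ *linked* if they have a common neighbour in the third part.

**Claim 2.** No vertex $x$ has a neighbourhood that meets each of $A,B,C$ and contains three pairwise linked vertices, one from each part.

*Proof.* Suppose $x$ is such a vertex. Write $V_0,V_1,V_2$ for $A,B,C$, with indices modulo $3$. There is a closed walk $h_0h_1\dots h_5h_0$ with $h_j\in V_j$ and $h_0,h_2,h_4\in N(x)$.

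A vertex of $V_0$ is adjacent to neither $h_0$ nor $h_3$, and to at most one end of each of $h_1h_2$ and $h_4h_5$. So it has at most two neighbours on the walk. The same holds for $V_1$ and $V_2$. As $\sum_j\mu(N(h_j))\ge6$, almost every vertex has exactly two such neighbours, and $\mu(N(h_j))=1$ for all $j$.

Within $A\cup B\cup C$, let $T_j$ be the set of common neighbours of $h_{j-1},h_{j+1}$. Let $D_j=D_{j+3}$ be the set of common neighbours of $h_j,h_{j+3}$. These nine sets partition almost all of $V$. Denote their measures by $t_j$ and $d_j$. Then
$$N(h_j)\approx T_{j-1}\cup T_{j+1}\cup D_j,\qquad t_{j-1}+t_{j+1}+d_j=1.$$
The differences $e_j=t_j-t_{j+3}$ satisfy $e_{j+2}=-e_j$ and have period $6$, so they vanish. Put $\sigma=t_0+t_1+t_2-1$. Then $d_j=t_j-\sigma$.

We have $T_j\subseteq V_j$ and $N(x)\lesssim T_0\cup T_2\cup T_4$. Therefore
$$t_j>0\quad\text{and}\quad0\le\sigma\le t_j\qquad\text{for all }j.$$

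We need one observation.

**(†)** If $\sigma=0$, there is an even $j$ such that no independent internal set contains almost all of $D_{j+1}\cup D_{j+2}$.

Suppose not, and choose $l$ with $d_l=t_l\le1/3$. Take independent sets containing almost all of $D_l\cup D_{l+1}$ and of $D_l\cup D_{l+2}$. A vertex of $D_l$ lying in both has neighbourhood $\lesssim T_l\cup T_{l+3}$, of measure at most $2/3$. This proves (†).

Since $T_j\cup T_{j+3}\subseteq V_j$ is independent, every vertex of $T_j$ has neighbourhood $\lesssim N(h_j)$, and hence $\approx N(h_j)$. So if $M$ meets $T_j$, it avoids $T_{j-1}\cup T_{j+1}\cup D_j$.

Moreover, $M$ meets some $T_j$. Otherwise $M\lesssim D_0\cup D_1\cup D_2$, a set of measure $1-2\sigma$, which contradicts (†). According to which sets $T_j$ it meets, $M$ is therefore of one of the following kinds:

- $M\lesssim W_j:=T_j\cup T_{j+3}\cup D_{j+1}\cup D_{j+2}$ for some $j$, which we may take to be even;
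- $M\approx N(h_j)$ for some $j$;
- $M\lesssim T_1\cup T_3\cup T_5$;
- $M\lesssim T_0\cup T_2\cup T_4$.

Define
$$K=\Big\{v:\sum_{j=1,3,5}\frac{\mu(N(v)\cap T_j)}{t_j}\ge2\Big\},\qquad K_j=\operatorname{In}(W_j\cup T_{j+2})\quad(j=0,2,4),$$
and put $E=\operatorname{In}(T_0\cup T_2\cup T_4)$.

These five closed sets are independent. For $K$, the sums belonging to two adjacent vertices add up to at most $3$. For the others, $\mu(W_j\cup T_{j+2})=2-t_{j+1}<2$ and $t_0+t_2+t_4\le3/2$.

They also cover $V$. A neighbourhood of the third kind misses measure at most $\sigma\le\min_jt_j$ of $T_1\cup T_3\cup T_5$, so its vertex is in $K$. For even $j$, the neighbourhood $N(h_j)$ is covered by $K$, and $N(h_{j+1})$ by $K_j$.

It remains to distribute $E$ among $K_0,K_2,K_4$. Suppose that $v\in E$ is adjacent to $v'\in K_j$. Their neighbourhoods partition $W_j\cup T_{j+2}\cup T_{j+4}$, which has measure $2$. Hence
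$$T_{j+3}\cup D_{j+1}\cup D_{j+2}\lesssim N(v').\tag{2}$$
In particular, $N(v')$ avoids $T_{j+2}\cup T_{j+4}$, so $N(v)$ contains almost all of that set. As $\mu(N(v))=1$, it follows that
$$\mu(T_j\setminus N(v))=\sigma.\tag{3}$$

If $\sigma=0$, then by (2) we can add all of $E$ to the set $K_j$ given by (†).

If $\sigma>0$, add $\{v\in E:\mu(T_j\setminus N(v))\le\sigma/3\}$ to $K_j$ for each even $j$. These three closed sets cover $E$, and (3) shows that independence is preserved.

Both cases contradict (b). ∎

### Step 3: central vertices

The *profile* of $v$ is the triple $\big(\mu(N(v)\cap A),\mu(N(v)\cap B),\mu(N(v)\cap C)\big)$. Call $v$ *central* if all three coordinates are at most $1/2$.

**Claim 3.** The profile of every central vertex has a zero coordinate.

*Proof.* Suppose that $x$ has profile $(a,b,c)$ with $0<a,b,c\le1/2$. Put $S=N(x)$, $S_A=S\cap A$ and $A'=A\setminus S$, and use the same notation for $B$ and $C$.

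If $p\in S_A$ and $q\in S_B$ are not linked, then $S,N(p),N(q)$ are disjoint up to null sets. So they partition almost all of $V$, and each has measure $1$. In particular,
$$a+b+c=1,\qquad B'\lesssim N(p),\qquad A'\lesssim N(q).$$
By Claim 2, every triple in $S_A\times S_B\times S_C$ contains an unlinked pair.

*Case 1: unlinked pairs in $S$ occur between at least two different pairs of parts.* By symmetry, take unlinked pairs $(p,q)\in S_A\times S_B$ and $(q',r)\in S_B\times S_C$.

Then $N(p)\cap N(r)\approx B'$ has measure $1-b$. So the sets $Y=N(p)\cap N(q')$ and $Y'=N(q)\cap N(r)$ have measure $b$. Also $Y\lesssim C$.

Take $z\in Y\cap C$. Then $N(z)\lesssim(S\setminus C)\cup Y'$. Since $\mu(S\setminus C)<1$, the vertex $z$ has a neighbour $u\in Y'$, and $N(u)\lesssim S\cup Y$. As $N(z)$ and $N(u)$ are disjoint, $2\le1+2b$. Hence $b=1/2$.

The partitions $(S,N(p),N(q))$ and $(S,N(r),N(q'))$ now contradict Claim 1.

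*Case 2: unlinked pairs in $S$ occur only between one pair of parts, say $A$ and $B$.* Then all pairs in $S_A\times S_B$ are unlinked. Fix one such pair $(p,q)$. Put $C_p=C\cap N(p)$ and $C_q=C\cap N(q)$, so that $\mu(C_p)=b$ and $\mu(C_q)=a$.

Every vertex of $S_A$ has neighbourhood $\approx B'\cup C_p$. Every vertex of $S_B$ has neighbourhood $\approx A'\cup C_q$.

If $M$ meets $C_q$, then (c) gives $z\in M\cap C_q$ whose neighbourhood avoids $S_A$. It also avoids $C$ and $A'$, so $N(z)\approx B$. By this and the symmetric argument:

| If $M$ meets | then $M$ avoids |
|---|---|
| $S_A$ | $B'\cup C_p$ |
| $S_B$ | $A'\cup C_q$ |
| $C_q$ | $B$ |
| $C_p$ | $A$ |

Put $X=S_A\cup C_q$ and $Y=S_B\cup C_p$. There are the following possibilities.

- $M$ meets both $X$ and $Y$. The table gives $M\approx S$ or $M\approx C$, so $S_C\lesssim M$.
- $M$ meets $X$ but not $Y$. Then $M\lesssim X\cup A'\cup S_C$, a set of measure $2-b$.
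- $M$ meets $Y$ but not $X$. Then $M\lesssim Y\cup B'\cup S_C$, a set of measure $2-a$.
- $M$ avoids $X$, $Y$ and $S_C$. Then $M\lesssim A'\cup B'$, a set of measure $1+c$.
- $M$ avoids $X$ and $Y$, and contains some $r\in S_C$. Since $N(r)\lesssim A'\cup B'$, we have $\mu(M\cap(A'\cup B'))\le c$. So $\mu(M\cap S_C)\ge1-c\ge c$, and $S_C\lesssim M$.

Thus $\operatorname{Maj}(S_C)$ and three independent sets of the form $\operatorname{In}(U)$ cover $V$, contradicting (b). ∎

### Step 4: the final colouring

By Claim 3, every central vertex has one of the profiles
$$m_{AB}=(\tfrac12,\tfrac12,0),\qquad m_{BC}=(0,\tfrac12,\tfrac12),\qquad m_{CA}=(\tfrac12,0,\tfrac12).$$
Central vertices with the same profile are non-adjacent. For instance, adjacent vertices $x,y$ of profile $m_{AB}$ would give partitions $(C,A,B)$ and $(C,N(x),N(y))$ contradicting Claim 1.

For each vertex of $G_i$, compute the proportions of the weights of $A_i,B_i,C_i$ that lie in its neighbourhood. If the largest proportion exceeds $1/2$, assign the vertex to a part attaining it.

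This gives independent internal sets $V_A,V_B,V_C$. The unassigned vertices are central, and split according to their profiles into internal sets $L_{AB},L_{BC},L_{CA}$.

Let $B^*$ be the set of vertices of $V_B$ with a neighbour in $L_{BC}$. For such a vertex, the second coordinate is a largest one and equals $1/2$. So it is central, and its profile must be $m_{AB}$.

Let $A^*$ be the set of vertices of $V_A$ with a neighbour in $L_{AB}\cup B^*$. By the same argument, all of them have profile $m_{CA}$.

The four internal sets
$$V_C,\qquad(V_B\setminus B^*)\cup L_{BC},\qquad(V_A\setminus A^*)\cup L_{AB}\cup B^*,\qquad L_{CA}\cup A^*$$
are independent and cover $V$. This contradicts (b) and proves Proposition 6. ∎

## 4. Four colours at the threshold

Call a nonzero weight function $\omega\colon V(H)\to[0,\infty)$ *admissible* if $\omega(N(v))\ge\omega(V(H))/3$ for every vertex $v$. Weights may be zero.

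**Theorem 7.** Every finite triangle-free graph with an admissible weight function is $4$-colourable.

We first deal with the twelve-vertex configurations. The *index graph* of a sequence $(x_i)$ of vertices has the indices as its vertices, with $i$ adjacent to $j$ when $x_i$ is adjacent to $x_j$.

**Lemma 8.** Let $F$ be a maximal triangle-free graph satisfying $\mathcal D_2$. Suppose that every vertex of $F$ is adjacent to exactly four terms of a sequence $(x_i)$ of length twelve. Then the index graph $X$ has no independent set of size five.

*Proof.* The graph $X$ is triangle-free and $4$-regular. In this proof, $N$ denotes neighbourhoods in $X$.

The *type* of $y\in V(F)$ is $\{i:yx_i\in E(F)\}$. It is an independent $4$-set of $X$. Adjacent vertices have disjoint types, and $x_i$ has type $N(i)$. We use four rules.

**(R1)** Any two non-adjacent indices lie in a common type. If $\tau$ is a type and $i\notin\tau$, then some type contains $i$ and is disjoint from $\tau\cup N(i)$.

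Both statements hold because non-adjacent vertices of $F$ have a common neighbour.

**(R2)** One of the two alternating triples of any hexagon in $X$ lies in a type.

This follows from $\mathcal D_2$.

**(R3)** Let $K$ be an independent $5$-set and $i\in K$. If some edge has both ends outside $K\cup N(i)$, then $K-i$ is not a type. We say that this edge *blocks* $i$ in $K$.

Otherwise, by (R1), the four indices outside $(K-i)\cup N(i)$ would form a type containing that edge.

**(R4)** Let $K$ be an independent $5$-set containing distinct *twins* $i,j$, meaning that $N(i)=N(j)$. Then $K-i$ and $K-j$ are not both types.

To prove this, suppose that $y$ has type $K-j$ and $y'$ has type $K-i$. Let $\rho$ be the set of three indices outside $K\cup N(i)$. A common neighbour $z$ of $y,x_j$ has type $\rho+j$. A common neighbour $z'$ of $y',x_i$ has type $\rho+i$. In the closed walk $x_i\,y\,z\,x_j\,y'\,z'\,x_i$, the types of each alternating triple cover eleven indices. Neither triple has a common neighbour, contradicting $\mathcal D_2$.

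Now suppose that $I=\{1,\dots,5\}$ is independent. The graph $J=X-I$ has seven vertices and $24-20=4$ edges. A vertex of degree $d$ in $J$ has $4-d$ neighbours in $I$; we write $N_I$ for this set. Adjacent vertices have disjoint sets $N_I$, so no component of $J$ is a single edge.

Apart from isolated vertices, $J$ is therefore one of the following five graphs.

*Case 1: the star $K_{1,4}$.* Its centre together with $I$ is an independent $6$-set. So $X$ is bipartite with sides of size six, and each vertex has two non-neighbours on the other side.

A type intersecting both sides must be a $4$-cycle component of the bipartite complement. By (R1), the bipartite complement consists of three such cycles. Thus $X$ is a hexagon with each vertex replaced by two twins.

By (R2), some type $\tau$ intersects all three twin pairs of one side, and so lies in that side. It contains exactly one member of some pair. By (R1), the other member lies in a type disjoint from $\tau$. That type cannot lie in the same side, where only two indices remain. Nor can it intersect both sides, since it would then contain the whole pair.

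*Case 2: two paths $p'pp''$ and $q'qq''$.* Let $z$ be the isolated vertex. The $2$-sets $P=N_I(p)$ and $Q=N_I(q)$ are disjoint, since a common element would have degree at most three. Say $I=P\cup Q\cup\{5\}$.

Put $P'=\{p',p''\}$ and $Q'=\{q',q''\}$. The vertices of $P'$ have $N_I=Q+5$, and those of $Q'$ have $N_I=P+5$. Consequently $N_I(z)=P\cup Q$. Each of $P,Q,P',Q'$ is a twin pair.

Let $I'=P'\cup Q'\cup\{z\}$. By (R4), choose $a\in P$ and $b\in Q$ such that deleting the twin of either one from $I$ does not leave a type. Choose $a'\in Q'$ and $b'\in P'$ in the same way with respect to $I'$.

Consider the hexagon $z,a,a',5,b',b$. A type containing $\{a,5,b\}$ lies in $I$, and a type containing $\{z,a',b'\}$ lies in $I'$. Our choices exclude both, contradicting (R2).

*Case 3: the tree with edges $pp',pp'',pq,qr$.* Let $z,z'$ be the isolated vertices. We may assume
$$N_I(p)=\{1\},\qquad N_I(q)=\{2,3\},\qquad N_I(r)=\{1,4,5\}.$$
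Then $N(1)=\{p,r,z,z'\}$. The non-edges between $\{p',p'',z,z'\}$ and $\{2,3,4,5\}$ form a perfect matching.

If $z$ missed some $j\in\{4,5\}$, a type containing both would have to be $\{z,j,p,q\}$, which is not independent. The same holds for $z'$. So by (R1) we may assume that $z,z',p',p''$ miss $2,3,4,5$, respectively.

Consider the hexagon $p,p',5,r,4,p''$. A type containing $\{p,4,5\}$ lies in $\{p,2,3,4,5\}$, where the edge $1r$ blocks both $2$ and $3$. A type containing $\{p',p'',r\}$ lies in $\{p',p'',r,z,z'\}$, where the edge $pq$ blocks both $z$ and $z'$. This contradicts (R2).

*Case 4: the path $p_1p_2p_3p_4p_5$.* Let $z,z'$ be the isolated vertices. The sets $N_I(p_1),N_I(p_2)$ partition $I$, as do $N_I(p_4),N_I(p_5)$. So each vertex of $I$ has two neighbours among $p_3,z,z'$. We may assume
$$N_I(p_3)=\{1,2\},\quad N_I(z)=I-1,\quad N_I(z')=I-2,\quad N_I(p_2)=\{3,4\},\quad 3\in N_I(p_4).$$

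Consider the hexagon $1,z',3,z,2,p_3$. A type containing $\{z,z',p_3\}$ lies in $\{z,z',p_1,p_3,p_5\}$. There the edge $3p_4$ blocks $p_1$, and the edge $3p_2$ blocks $p_5$.

Hence some type contains $\{1,2,3\}$, and it must lie in $I$. The edge $p_2p_3$ blocks $5$ in $I$, so this type is $I-4$. Thus $p_3p_4$ does not block $4$, which forces $N_I(p_4)=\{3,4\}$.

Now $3$ and $4$ are twins. Exchanging their roles shows that $I-3$ is also a type, contradicting (R4).

*Case 5: the cycle $p_1p_2p_3p_4$.* There are only three isolated vertices, so every vertex of $I$ has a neighbour on the cycle. Thus $N_I(p_1)\cup N_I(p_3)$ and $N_I(p_2)\cup N_I(p_4)$ partition $I$. We may assume
$$N_I(p_1)=N_I(p_3)=\{1,2\},\qquad N_I(p_2)=\{3,4\},\qquad N_I(p_4)=\{3,5\}.$$
The vertices $p_1,p_3$ and the three isolated vertices form an independent $5$-set. Deleting it leaves the path $4,p_2,3,p_4,5$ and two isolated vertices. This is Case 4. ∎

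**Proof of Theorem 7.** Suppose that $H$ is a counterexample. By adding edges, we may assume that it is maximal triangle-free. Choose an admissible $\omega$ whose support $S$ is minimal under inclusion, scaled to have total weight $3$. Put $F=H[S]$.

*Step 1: any two non-adjacent vertices of $H$ have a common neighbour in $S$.*

Suppose that $u,v$ do not, and let $u'$ be a common neighbour of them in $H$. The neighbourhoods of $u,v,u'$ in $S$ are disjoint independent sets of weight $1$. Proposition 6, applied to a constant sequence, gives an independent set $P\subseteq S$ of weight at least $2$.

Admissibility forces $\omega(P)=2$, and forces $P$ to be completely joined to $Z=S\setminus P$. Every vertex of $H$ is then adjacent to all of $Z$ or to none of it.

Fix $p\in P$ and $z\in Z$. The vertices outside $N(p)\cup N(z)$ have all their $S$-neighbours in $P-p$, which has weight less than $2$. They form an independent set. So $\chi(H)\le3$, a contradiction.

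It follows that $F$ is maximal triangle-free. It also follows that $M_v=N(v)\cap S$ is a maximal independent set of $F$ for every $v\in V(H)$.

*Step 2: tight sequences.*

If $F$ were a blow-up of an Andrásfai or Vega graph, Lemma 4 would give four vertices intersecting every $M_v$. Their neighbourhoods would $4$-colour $H$. So $F$ is not such a blow-up, and it fails $\mathcal D_4$ by Theorem A.

Call a sequence of $3m$ vertices of $S$ *tight* if every vertex of $S$ is adjacent to at most $m$ of its terms. For such a sequence,
$$3m\le\sum_i\omega(N(x_i))=\sum_{y\in S}\omega(y)\,|\{i:yx_i\in E(H)\}|\le3m.$$
So every vertex of $S$ is adjacent to exactly $m$ terms. The index graph is $m$-regular on $3m$ vertices, and therefore $m$ is even.

The minimality of $S$ has the following consequence.

**(‡)** If every vertex of $H$ is adjacent to at most $m$ terms of a tight sequence of length $3m$, then every vertex of $S$ occurs in the sequence.

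Indeed, subtract from $\omega$ the largest multiple of the multiplicity function of the sequence that keeps it nonnegative. The result satisfies the admissibility inequalities and has smaller support. So it is zero.

*Step 3: there is no tight sequence of length six.*

Such a sequence is an induced hexagon $h_0\dots h_5$. Partition $S$ into nine independent sets: the sets $T_j$ of common neighbours of $h_{j-1},h_{j+1}$, and the sets $D_j=D_{j+3}$ of common neighbours of $h_j,h_{j+3}$. Since there are no triangles,
$$\begin{aligned}N_F(T_j)&\subseteq T_{j-1}\cup T_{j+1}\cup T_{j+3}\cup D_j,\\ N_F(D_j)&\subseteq T_j\cup T_{j+3}\cup D_{j+1}\cup D_{j+2}.\end{aligned}\tag{4}$$

A hexagon is not maximal triangle-free. So by (‡), some $v\in V(H)$ has three neighbours on it, say $h_0,h_2,h_4$. Then $M_v\subseteq T_0\cup T_2\cup T_4$.

As $\chi(H)\ge5$, some vertex $u$ is adjacent to none of $v,h_0,h_2,h_4$. By Step 1, $M_u$ intersects the neighbourhoods of all four. After a rotation, we may assume that it contains some $p\in T_0$.

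Any two vertices of $M_u$ have a common neighbour in $S$. By (4), $M_u$ is therefore disjoint from $T_1\cup T_5$. It follows that $M_u$ intersects each of
$$D_0,\qquad T_3\cup D_2,\qquad T_3\cup D_1.$$
A common neighbour in $S$ of $p$ and a vertex of $M_u\cap D_0$ lies in $T_3$. We have thus shown:

**(∗)** For every tight hexagon, there is an edge between $T_j$ and $T_{j+3}$ for some $j$.

Moreover, $M_u$ intersects all three sets of one of the triples $(T_0,T_3,D_0)$ and $(D_0,D_1,D_2)$. Call this triple $(V_0,V_1,V_2)$, with indices modulo $3$. By (4), a vertex of $S$ with neighbours in two of these sets lies in the third.

Choose a vertex of $M_u$ in each of the three sets, and a common neighbour in $S$ for each pair of them. This gives a closed walk $h'_0\dots h'_5h'_0$ with $h'_j\in V_j$.

This walk is tight. A vertex of $S$ with neighbours in only one $V_j$ is adjacent to at most two terms. A vertex with neighbours in two of the sets lies in the third, and is adjacent to at most one end of each of the two remaining edges of the walk.

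For this new hexagon, $T'_j\cup T'_{j+3}\subseteq V_j$ is independent for every $j$. This contradicts (∗).

*Step 4: conclusion.*

By Steps 2 and 3, $F$ satisfies $\mathcal D_3$ and has a tight sequence of length twelve. By Lemma 8, every vertex of $H$ is adjacent to at most four of its terms. By (‡), the sequence contains all of $S$, so $F$ has maximum degree at most four.

Hence $F$ does not contain the Grötzsch graph. By Theorem A, it is a blow-up of an Andrásfai graph, contradicting Step 2. ∎

## 5. Below the threshold

**Proposition 9.** For every $\gamma>0$ there is $\eta>0$ such that every $n$-vertex triangle-free graph with $\chi(G)\ge5$ and $\delta(G)\ge(1/3-\eta)n$ has an independent set of size at least $(2/3-\gamma)n$.

*Proof.* Otherwise there are counterexamples $G_i$ of order $n_i$ with $\eta_i\to0$. Adding edges, we may assume that they are maximal triangle-free. After passing to a subsequence, one of two cases holds.

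In the first case, there are non-adjacent $u_i,v_i$ whose number of common neighbours is $o(n_i)$. Let $z_i$ be a common neighbour. The sets
$$N(u_i)\setminus N(v_i),\qquad N(v_i),\qquad N(z_i)$$
are disjoint and independent, and each has size $(1/3+o(1))n_i$. Proposition 6 with uniform weights gives a contradiction.

In the second case, the hypothesis of Lemma 5 holds with a fixed $\varepsilon>0$. Passing to a further subsequence, all $G_i$ are blow-ups of one graph $H$, and the relative sizes of the classes converge. The limit is an admissible weight function on $H$, possibly with zeros. Theorem 7 gives $\chi(G_i)=\chi(H)\le4$, again a contradiction. ∎

**Proof of Theorem 3.** Choose $\eta_0\le0.001$ so that Proposition 9 applies with $\gamma=0.001$. Theorem 7 gives $t>0$. Write $\delta=\delta(G)$.

Let $P$ be a maximum independent set, and put $Q=V(G)\setminus P$. Then
$$(2/3-0.001)n\le|P|\le n-\delta\le(2/3+0.001)n.$$
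Each $v\in Q$ has a neighbour in $P$, whose neighbourhood lies in $Q$ and is disjoint from $N(v)$. So $v$ has at most $|Q|-\delta\le0.002n$ neighbours in $Q$. Therefore
$$|N(v)\cap P|\ge(1/3-0.003)n\ge0.49|P|.\tag{5}$$

Let $B$ be the set of non-isolated vertices of $G[Q]$. Applying (5) to a neighbour in $Q$ shows that every vertex of $B$ has at least $0.49|P|$ non-neighbours in $P$. By averaging, some vertex of $P$ has at least $0.49|B|$ non-neighbours in $B$. Hence
$$|P|\le n-\delta-0.49|B|.\tag{6}$$

Since $\chi(G)\ge5$, the graph $G[B]$ has an odd cycle. Take a shortest one, of length $\ell$. Each vertex of $P$ has at most $(\ell-1)/2$ neighbours on it. Thus (5) gives
$$\ell(1/3-0.003)\le(\ell-1)(1/3+0.0005),$$
and so $\ell\ge95$.

Each vertex of $B$ has at most two neighbours on the cycle. Indeed, the cycle has no chords. Three neighbours of an outside vertex would cut it into three arcs of length at least two, and an odd one of these would yield a shorter odd cycle in $G[B]$. Vertices of $Q\setminus B$ have no neighbours on the cycle.

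Summing degrees along the cycle, and using (6) and $\ell\ge95$, we get
$$\ell\delta\le\frac{\ell-1}2|P|+2|B|\le\frac{\ell-1}2(n-\delta)-0.22\,\ell|B|.$$
Since $n-3\delta=3t$, this rearranges to
$$\frac{n-\delta}2+0.22\,\ell|B|\le\frac32\ell t.$$
Therefore $|B|\le7t$ and $\ell\ge(n-\delta)/(3t)\ge2n/(9t)$. ∎

## 6. Proof of Theorem 1

Put $d=k-3\ge2$, so that $1-1/(k-2)=d/(d+1)$.

**Upper bound.** Let $G$ be triangle-free with $\chi(G)\ge k$ and $\delta(G)=n/3-t$. If $t>\eta_0n$, there is nothing to prove. Otherwise apply Theorem 3, and let $B$ be the set of non-isolated vertices of $G-P$.

Then $\chi(G[B])\ge k-1=d+2$. By Theorem B,
$$\frac{2n}{9t}<c_d(7t)^{1/d}.$$
Hence $t\ge c\,n^{d/(d+1)}$ with $c=c(k)>0$. This holds for every $n$.

**Lower bound.** We add a Mycielski step to the Schrijver–Hajnal construction of [2]. Let $n$ be large, and put
$$s=\lfloor n^{1/(d+1)}\rfloor,\qquad m=2s+d,\qquad q=\left\lfloor\frac{2n}{3m}\right\rfloor.$$

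Let $B$ be the Schrijver graph. Its vertices are the $s$-subsets of $\mathbb Z/m$ containing no two consecutive elements, and two sets are adjacent when they are disjoint. It has chromatic number $d+2$ [14]. It is triangle-free because $3s>m$. Its order is
$$N=\frac m{s+d}\binom{s+d}d=O_d(s^d).$$

Add the following vertices and edges.

- For each $b\in V(B)$, add a vertex $b'$ joined to the neighbours of $b$ in $B$. Call the set of these vertices $B'$.
- For each $j\in\mathbb Z/m$, add a set $W_j$ of $q$ vertices, joined to every $b\in V(B)$ with $j\in b$. Put $W=\bigcup_jW_j$.
- Add a set $Z$ of $n-mq-2N$ vertices, completely joined to $W\cup B'$.

The set $W\cup B'$ is independent. So a triangle would avoid $Z$ and contain an edge of $B$. The ends of such an edge have no common neighbour in $B$, $B'$ or $W$. Thus the graph is triangle-free.

It contains the Mycielskian of $B$, formed by $B$, $B'$ and one vertex of $Z$. Its chromatic number is therefore at least $d+3=k$ [13].

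Finally, every degree is at least
$$\min\{sq,|Z|\}\ge\frac n3-\max\Big\{\frac{dn}{3m}+s,\ 2N\Big\}=\frac n3-O_d\big(n^{d/(d+1)}\big).$$
This proves Theorem 1. ∎

For Corollary 2, Theorem 1 shows that for large $n$, chromatic number at least $k\ge5$ is possible if $k-2<1/\varepsilon$ and impossible if $k-2>1/\varepsilon$. Chromatic number four is attained by Häggkvist's graphs [5].

## References

1. B. Andrásfai, P. Erdős and V. T. Sós, On the connection between chromatic number, maximal clique and minimal degree of a graph, *Discrete Math.* 8 (1974), 205–218.
2. R. Bourneuf, P. Charbit and S. Thomassé, A Dense Neighborhood Lemma: applications of partial concept classes to domination and chromatic number, arXiv:2504.02992.
3. S. Brandt and S. Thomassé, Dense triangle-free graphs are four-colorable: a solution to the Erdős–Simonovits problem, manuscript.
4. P. Erdős and M. Simonovits, On a valence problem in extremal graph theory, *Discrete Math.* 5 (1973), 323–334.
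5. R. Häggkvist, Odd cycles of specified length in non-bipartite graphs, in *Graph Theory (Cambridge, 1981)*, North-Holland, 1982, 89–99.
6. D. Haussler and E. Welzl, ε-nets and simplex range queries, *Discrete Comput. Geom.* 2 (1987), 127–151.
7. G. Jin, Triangle-free four-chromatic graphs, *Discrete Math.* 145 (1995), 151–170.
8. H. A. Kierstead, E. Szemerédi and W. T. Trotter, On coloring graphs with locally small chromatic number, *Combinatorica* 4 (1984), 183–185.
9. J. Kim, H. Liu, C. Shangguan, G. Wang, Z. Wu and Y. Xue, Stability with minuscule structure for chromatic thresholds, arXiv:2506.14748.
10. H. Liu, C. Shangguan, J. Skokan and Z. Xu, Beyond chromatic threshold via the (p,q)-theorem, and a sharp blow-up phenomenon, arXiv:2403.17910.
11. T. Łuczak, J. Polcyn and C. Reiher, Strong Brandt–Thomassé theorems, arXiv:2406.10745.
12. T. Łuczak and S. Thomassé, Coloring dense graphs via VC-dimension, arXiv:1007.1670.
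13. J. Mycielski, Sur le coloriage des graphes, *Colloq. Math.* 3 (1955), 161–162.
14. A. Schrijver, Vertex-critical subgraphs of Kneser graphs, *Nieuw Arch. Wisk.* (3) 26 (1978), 454–461.
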